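\documentclass[11pt]{amsart}

\usepackage{amssymb,amsmath,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}

\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{notation}[theorem]{Notation}

\numberwithin{equation}{section}

\newcommand{\area}{\operatorname{area}}
\newcommand{\red}{\operatorname{red}}
\newcommand{\Diff}{\operatorname{Diff}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}

\begin{document}

\title[An algorithm to classify Heegaard splittings]{An algorithm to classify the Heegaard splittings of an atoroidal 3-manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

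\begin{abstract}
We give an algorithm to decide whether two Heegaard splittings of a closed orientable atoroidal 3-manifold are isotopic, and to list the splittings of each genus without repetition. The manifold may be Haken or reducible, and the splittings may be weakly reducible or stabilized.
\end{abstract}

\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}\label{Sintro}

Let $M$ be a closed orientable 3-manifold. By a Heegaard splitting of $M$ we mean an ordered pair $(V,W)$ of handlebodies that cover $M$ and meet exactly in their common boundary. Two splittings $(V,W)$ and $(V',W')$ are isotopic if an ambient isotopy carries $V$ to $V'$. The classification problem asks for a list of the splittings of $M$ in which every isotopy class occurs exactly once. We call $M$ atoroidal if it contains no embedded incompressible torus. Li solved one half of the problem for these manifolds.

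\begin{theorem}[\cite{Li}]\label{TLi}
There is an algorithm which, given $g$ and a closed orientable irreducible atoroidal 3-manifold $M$, constructs finitely many Heegaard splittings that represent all the isotopy classes of genus $g$.
\end{theorem}

The Haken case goes back to Johannson \cite{Joh}, and Lackenby \cite{La} proved the corresponding theorem for simple manifolds with boundary. As Li points out, the list in Theorem~\ref{TLi} may represent a class several times. Repetitions have since been removed in two settings. Johnson \cite{Jo} treated manifolds with boundary that have a partially flat angled ideal triangulation. Colding, Gabai and Ketover \cite{CGK}, building on \cite{Li} and \cite{CG}, classified the \emph{irreducible} splittings of closed \emph{non-Haken} hyperbolic manifolds. Their theorem does not cover Haken manifolds, and it does not compare stabilized splittings. In this paper we remove the repetitions from Theorem~\ref{TLi} in all cases, and we drop the hypothesis that $M$ is irreducible.

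\begin{theorem}\label{Tmain}
There is an algorithm to decide whether two given Heegaard splittings of a closed orientable atoroidal 3-manifold $M$ are isotopic. There is also an algorithm which, given $M$ and $g$, constructs a finite list containing exactly one splitting from each isotopy class of genus $g$.
\end{theorem}

The same holds for unordered splittings, since we can test both orders. By the Reidemeister--Singer theorem, any two splittings become isotopic after enough stabilizations. So Theorem~\ref{Tmain} immediately gives the following corollary. Its second part addresses a question raised in the introduction of \cite{CGK}.

\begin{corollary}\label{Cstab}
For closed orientable atoroidal 3-manifolds, there are algorithms to decide whether a Heegaard splitting is stabilized, and to compute the least genus of a common stabilization of two splittings.
\end{corollary}

The proof of Theorem~\ref{Tmain} also yields a test for strong irreducibility.

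\begin{theorem}\label{Tsi}
There is an algorithm to decide whether a Heegaard splitting of a closed orientable hyperbolic 3-manifold is strongly irreducible.
\end{theorem}

A toroidal manifold may have infinitely many isotopy classes of splittings of one genus \cite{BD}, so the second part of Theorem~\ref{Tmain} needs the atoroidal hypothesis. The first part makes sense for toroidal manifolds, and we do not prove it for them. Our argument depends on an area bound for minimal surfaces of bounded genus, and twisting along an incompressible torus can destroy such a bound.

The main case is that $M$ is hyperbolic. We take from \cite{CGK} the idea of using min-max theory to bound area along an isotopy, together with the fact that surfaces of bounded area without small essential curves have finitely many combinatorial models. In \cite{CGK}, strong irreducibility is what keeps small curves from appearing. In our setting they do appear, and we use them to untelescope the splitting in the sense of Scharlemann and Thompson \cite{ST}. This leads to an induction over generalized Heegaard splittings. Sequences of such splittings were used to compare Heegaard surfaces by Bachman \cite{Ba} and by Johnson \cite{Jo}. The new step is to apply min-max theory to all the levels of a generalized splitting at once, with one parameter for each thick level. As a result we never need the thin levels to be incompressible.

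In section~\ref{Sghs}, we translate the isotopy problem into a connectivity problem for a graph of generalized splittings. In section~\ref{Ssmall}, we define balanced splittings. We show that a small essential curve on a balanced splitting produces a weak reduction, and that all small weak reductions lead to the same place in the graph. In section~\ref{Smodel}, we construct finitely many models for the splittings with bounded area and no small essential curve. In section~\ref{Spath}, we construct isotopies through balanced splittings of bounded area. The algorithm for hyperbolic manifolds is in section~\ref{Sproof}. In section~\ref{Srest}, we collect the known classification for the Seifert fibered manifolds that remain, and we pass to connected sums using a theorem of Freedman and Scharlemann \cite{FS}.

\begin{notation}
Manifolds are given to an algorithm by triangulations, and surfaces as subcomplexes of subdivisions. Surfaces are embedded but may be disconnected. A curve is a simple closed curve, and it is essential if it bounds no disk in the surface. We write $N(X)$ for a regular neighborhood of $X$. In sections \ref{Sghs} to \ref{Sproof}, $M$ is a closed orientable hyperbolic 3-manifold. In particular, every 2-sphere in $M$ bounds a ball on exactly one side.
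\end{notation}

\section{Generalized Heegaard splittings}\label{Sghs}

A \textbf{compression body} $C$ is obtained from $S\times[0,1]$, where $S$ is a closed connected orientable surface, by attaching 2-handles along $S\times\{0\}$ and filling some of the resulting spheres with balls. We write $\partial_+C=S\times\{1\}$ and $\partial_-C=\partial C-\partial_+C$. Each component of $\partial_-C$ is $\pi_1$-injective. We allow spheres in $\partial_-C$, and $C$ is irreducible if there are none. If $\partial C$ contains no sphere and $C$ is not a product, then $\partial_+C$ is compressible.

\begin{definition}\label{Dghs}
A \textbf{generalized splitting} is a non-empty closed transversely oriented surface $\Sigma\subset M$, with each component labeled \textbf{thick} or \textbf{thin}, such that
\begin{enumerate}
\item each component $C$ of $M$ cut along $\Sigma$ is a compression body, with $\partial_+C$ thick and $\partial_-C$ thin,
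\item for each such $C$, the transverse orientation either points out of $C$ along $\partial_+C$ and into $C$ along $\partial_-C$, or does the opposite,
\item every closed curve that is transverse to $\Sigma$ and meets it has a negative crossing.
\end{enumerate}
We call the $C$'s the \textbf{bodies} of $\Sigma$. A body is \textbf{lower} in the first case of (2) and \textbf{upper} in the second. Each thick component $S$ is the positive boundary of one lower and one upper body. A \textbf{lower} (\textbf{upper}) \textbf{meridian} is an essential curve in $S$ that bounds a disk in this lower (upper) body, and we call the disk a meridian disk. A curve may be a meridian of both kinds. Isotopies of generalized splittings are required to respect the labels and the orientation.
\end{definition}

A Heegaard splitting is a generalized splitting with one component. In general, build the lower bodies from 0- and 1-handles and the upper bodies from 2- and 3-handles. By (3) this is a handle decomposition of $M$. After the 1-handles are moved off the 2- and 3-handles, the handles of index at most one form one side of a Heegaard splitting. This splitting is the \textbf{amalgamation} of $\Sigma$ \cite{Sc1}, and it is well defined up to isotopy \cite[Proposition 3.1]{La}. We call its genus the genus of $\Sigma$. It equals
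\[
1+\sum_{S\text{ thick}}(g(S)-1)-\sum_{F\text{ thin}}(g(F)-1).
\]

We use three standard moves, each of which produces another generalized splitting.
\begin{enumerate}
\item[(U)] \emph{Untelescoping.} Let $\cD$ and $\cE$ be systems of disks in the lower and upper bodies at a thick component $S$, with all the disks disjoint and all their boundaries in $S$. The systems may be empty and the boundaries may be inessential. Replace $S$ by disjoint copies of the compressed surfaces $S_{\cD}$, $S_{\cD\cE}$ and $S_{\cE}$, in this order. The middle surface is thin and the other two are thick. We denote the result by $\Sigma_{\cD,\cE}$.
\item[(C)] \emph{Consolidation.} If a body is a product, delete its two boundary components.
\item[(B)] \emph{Ball deletion.} Delete a thin sphere and everything in the ball that it bounds.
\end{enumerate}
Moves (U) and (C) preserve the amalgamation, because one handle decomposition serves before and after the move. Move (B) removes from the amalgamation a connected summand that is a splitting of $S^3$. By Waldhausen's theorem \cite{Wa}, this amounts to zero or more destabilizations.

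We say $\Sigma$ is \textbf{reduced} if no component is a sphere and no body is a product. In that case the bodies are irreducible, and each thick component has meridians of both kinds. Every $\Sigma$ has a canonical reduced form, which we construct in two steps.

First apply (B) to all the maximal balls bounded by thin spheres, and call the result $\Sigma^\flat$. Its bodies are irreducible, so a ball whose boundary misses $\Sigma$ is disjoint from $\Sigma^\flat$. Thus $\Sigma^\flat$ consists of exactly those components of $\Sigma$ that lie in no ball whose boundary misses $\Sigma$. In particular it contains no sphere, and
\begin{equation}\label{Eflat}
\text{$\Sigma^\flat$ is unchanged if $\Sigma$ is modified inside disjoint balls that miss $\Sigma^\flat$.}
\end{equation}
Next, the product bodies of $\Sigma^\flat$ group its components into maximal stacks of parallel surfaces, alternately thick and thin. Applying (C) as often as possible removes each stack of even size and leaves one surface from each stack of odd size. The result $\red(\Sigma)$ is reduced and well defined up to isotopy.

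If $\Sigma$ is reduced and $\cD$ and $\cE$ are non-empty systems of meridian disks as in (U), we call $\red(\Sigma_{\cD,\cE})$ a \textbf{reduction} of $\Sigma$.

\begin{lemma}\label{Lred}
If $\Sigma'$ is obtained from $\Sigma$ by (C), then $\red(\Sigma')$ is isotopic to $\red(\Sigma)$. If it is obtained by (U), then $\red(\Sigma')$ is isotopic to $\red(\Sigma)$ or to a reduction of $\red(\Sigma)$.
\end{lemma}
\begin{proof}
The two parallel components deleted by (C) either both belong to $\Sigma^\flat$ or both do not. In the first case $(\Sigma')^\flat$ is obtained from $\Sigma^\flat$ by (C). In the second case $(\Sigma')^\flat=\Sigma^\flat$ by \eqref{Eflat}. This proves the first statement.

Now let $\Sigma'=\Sigma_{\cD,\cE}$, with the disks at $S$. If $S\not\subset\Sigma^\flat$, the move takes place inside a ball bounded by a thin sphere, and \eqref{Eflat} applies. Otherwise the disks miss all such balls, and by \eqref{Eflat} we may assume $\Sigma=\Sigma^\flat$.

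If some disk has inessential boundary, choose one whose boundary is innermost in $S$. It cuts a ball from its body. Omitting this disk changes $\Sigma'$ only by an isotopy and the removal of two concentric spheres. So we may assume that all the disks are meridian disks.

If one system is empty, then (C) takes $\Sigma'$ back to $\Sigma$. If neither is empty, then neither body at $S$ is a product. The consolidations that take $\Sigma$ to $\red(\Sigma)$ can therefore be performed on $\Sigma'$, and they take it to $\red(\Sigma)_{\cD,\cE}$. The first statement finishes the proof.
\end{proof}

The \textbf{complexity} of a reduced splitting is the sum of $5^{g(S)}$ over its thick components $S$. A reduction strictly decreases the complexity. To see this, let $g(S)=\gamma$. The components of $S_{\cD}$ have genus less than $\gamma$, and their genera add up to at most $\gamma$. So those that are not spheres contribute at most $2\cdot5^{\gamma-1}$, and the same holds for $S_{\cE}$.

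\begin{definition}
Fix a number $g$. Let $\cG_d$ be the graph whose vertices are the isotopy classes of reduced splittings with genus at most $g$ and complexity at most $d$, and whose edges join each splitting to its reductions.
\end{definition}

\begin{lemma}\label{Lgraph}
Two Heegaard splittings of genus $g$ are isotopic if and only if they lie in the same component of $\cG_d$, where $d=5^g$.
\end{lemma}
\begin{proof}
Isotopic splittings are the same vertex. Conversely, assign to each vertex its amalgamation, stabilized up to genus $g$. Stabilization is well defined up to isotopy, so this isotopy class does not change along an edge.
\end{proof}

Let $\Sigma$ be a vertex of complexity $d$. A \textbf{weak reduction} of $\Sigma$ is a pair $r=(c^-,c^+)$ of disjoint curves on one thick component, with $c^-$ a lower and $c^+$ an upper meridian. The curves determine their disks up to isotopy, so $r$ determines a reduction $\Sigma_r$. We write $r\approx r'$ if $\Sigma_r$ and $\Sigma_{r'}$ lie in the same component of $\cG_{d-1}$.

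\begin{lemma}\label{Lcompatible}
Let $\Sigma$ be as above.
\begin{enumerate}
\item Every reduction of $\Sigma$ lies in the same component of $\cG_{d-1}$ as some $\Sigma_r$.
\item If $r$ and $r'$ lie on different thick components, then $r\approx r'$.
\item If $r$ and $r'$ lie on the same thick component $S$, and a meridian $b\subset S$ misses their four curves, then $r\approx r'$.
\end{enumerate}
\end{lemma}
\begin{proof}
Suppose we enlarge $\cD$ by a disk $D'$. Let $T$ be the component of $S_{\cD}$ that contains $\partial D'$, and let $\cE'$ consist of the disks of $\cE$ with boundary in $T$. In $\Sigma_{\cD,\cE}$, untelescope $T$ along $D'$ and $\cE'$. The new thick surface $T_{\cE'}$ is parallel to the thin surface $T_{\cE'}\subset S_{\cD\cE}$, and consolidating them gives $\Sigma_{\cD\cup D',\cE}$. The same applies to $\cE$. By Lemma~\ref{Lred}, enlarging non-empty systems of meridian disks does not change the component of $\cG_{d-1}$ that contains the reduction. This proves (1). It also shows that
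\begin{equation}\label{Eswap}
r\approx r'\quad\text{if $r'$ is obtained by replacing one curve of $r$ by a disjoint one.}
\end{equation}

For (2), untelescope along both $r$ and $r'$, and apply Lemma~\ref{Lred} in the two possible orders.

For (3), suppose that $b$ is an upper meridian, the other case being symmetric. Let $r=(c^-,c^+)$ and $r'=(e^-,e^+)$. By \eqref{Eswap}, $r\approx(c^-,b)$ and $r'\approx(e^-,b)$. Let $D$ and $D'$ be meridian disks for $c^-$ and $e^-$ that meet only in arcs. Surgery on $D$ along an outermost subdisk of $D'$ gives two disks, at least one of which is a meridian disk. This disk misses $D$ and $b$, and it meets $D'$ in fewer arcs. So $c^-$ and $e^-$ are joined by a sequence of lower meridians that miss $b$, with consecutive ones disjoint. Now apply \eqref{Eswap} along the sequence.
\end{proof}

The same surgery shows that any two meridian disks in a body are joined by a sequence of meridian disks with consecutive ones disjoint. We need one more elementary fact.

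\begin{lemma}\label{Lcap}
Let $\Sigma$ be reduced, and let $\Sigma^\circ$ be obtained from $\Sigma$ by deleting the interiors of finitely many disjoint disks. Then each component of $M-\Sigma^\circ$ is irreducible. Any surface obtained by capping off $\Sigma^\circ$ with disks is isotopic to $\Sigma$ relative to $\Sigma^\circ$.
\end{lemma}
\begin{proof}
The exterior of $\Sigma^\circ$ is obtained by attaching 1-handles to the disjoint union of the bodies, so it is irreducible. In an irreducible manifold, two systems of disjoint disks with the same boundary are isotopic relative to the boundary, by the innermost disk argument.
\end{proof}

\section{Small curves on a balanced splitting}\label{Ssmall}

\begin{notation}\label{Nconst}
We fix $d$ and a positive number $R$ less than the injectivity radius of $M$, and we set
\[
n=2d+4,\qquad \kappa=12n+4,\qquad K=\kappa^{d+1},\qquad \eta=\frac{R}{3K^2}.
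\]
In sections \ref{Ssmall} to \ref{Spath}, $\Sigma$ is a smooth reduced splitting with genus at most $g$ and complexity $d$. Its thick components are $S_1,\dots,S_m$, so $m\le d$. All diameters are measured in $M$.
\end{notation}

Let $\rho_i^-$ and $\rho_i^+$ be the infima of the diameters of the lower and of the upper meridians on $S_i$. We cut these numbers off at $\eta$ and $R$ and compare them:
\[
\hat\rho_i^{\pm}=\min\{\max\{\rho_i^\pm,\eta\},R\},\qquad h_i(\Sigma)=\log_2\bigl(\hat\rho_i^-/\hat\rho_i^+\bigr).
\]
Let $\sigma(\Sigma)$ be the infimum of the diameters of all the essential curves in $\Sigma$, including those on thin components. The numbers $h_i(\varphi(\Sigma))$ and $\sigma(\varphi(\Sigma))$ depend continuously on the diffeomorphism $\varphi$.

\begin{definition}
We say $\Sigma$ is \textbf{balanced} if $|h_i(\Sigma)|<1$ for all $i$. It is \textbf{wide} if $\sigma(\Sigma)>\eta$, and \textbf{pinched} if $\sigma(\Sigma)<2\eta$. A weak reduction is \textbf{small} if both of its curves have diameter less than $3K\eta$.
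\end{definition}

All these conditions are open, and every $\Sigma$ is wide or pinched, possibly both. We use balance only through the following consequence of the definition.
\begin{equation}\label{Ebal}
\parbox{0.85\textwidth}{If $\Sigma$ is balanced, $\eta\le\mu\le R/2$, and $S_i$ has a meridian of diameter less than $\mu$, then $S_i$ has meridians of both kinds of diameter less than $2\mu$.}
\end{equation}

\begin{lemma}\label{Lsphere}
Let $B$ be a ball with $\partial B$ transverse to $\Sigma$. If $B$ contains an essential curve of $\Sigma$, then some component of $\partial B\cap\Sigma$ is a meridian.
\end{lemma}
\begin{proof}
Suppose first that all the curves of $\partial B\cap\Sigma$ are inessential. Delete slight enlargements of the maximal disks that they bound in $\Sigma$. The remaining surface $\Sigma^\circ$ misses $\partial B$. By Lemma~\ref{Lcap}, $\partial B$ bounds a ball that misses $\Sigma^\circ$, and this ball must be $B$. So $B\cap\Sigma$ lies in the deleted disks, contrary to the hypothesis.

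Hence there is an essential curve $b$ that is innermost in $\partial B$ among the essential ones. It bounds a disk in $\partial B$ whose interior meets $\Sigma$ only in inessential curves. Replace the subdisks bounded by the outermost of these curves with the disks that the curves bound in $\Sigma$. This shows that $b$ is null-homotopic in a body $C$. Since $\partial_-C$ is $\pi_1$-injective, $b$ lies in $\partial_+C$, and it is a meridian by Dehn's lemma.
\end{proof}

The meridian in Lemma~\ref{Lsphere} need not lie on the component where the small curve was found. This is the reason for balancing all the thick components at the same time.

\begin{lemma}\label{Lscale}
Suppose $\Sigma$ is balanced and $\eta\le\lambda\le R/K$. Let $\mathcal C$ be a non-empty set of at most four essential curves in $\Sigma$, each of diameter less than $\lambda$. Then there is a weak reduction formed by two curves $b$ and $c$ of diameter less than $K\lambda$, such that $b$ has distance more than $\lambda$ from $c$ and from every curve in $\mathcal C$.
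\end{lemma}
\begin{proof}
We keep a list of essential curves, starting with $\mathcal C$. At step $j=0,1,\dots$ the list has at most $4+2j$ curves, all of diameter less than $\mu=\kappa^j\lambda$. We will see that $j\le m$. So the list has at most $n$ curves, and $\kappa\mu\le K\lambda\le R$.

Choose a point $p$ on a listed curve. The distance from $p$ maps each listed curve to an interval of length less than $\mu$, and the closed $\mu$-neighborhoods of these intervals have total length less than $3n\mu$. So we can choose a positive radius, less than $(3n+1)\mu$ and outside these neighborhoods, such that the ball $B$ of this radius about $p$ has boundary transverse to $\Sigma$. The ball is embedded and contains the curve through $p$. Its boundary has distance more than $\mu$ from every listed curve. By Lemma~\ref{Lsphere}, there is a meridian $b\subset\partial B$, say on $S_i$. Its diameter is less than $(6n+2)\mu=\kappa\mu/2$.

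If the list contains meridians of both kinds on $S_i$, then one of them forms the required weak reduction with $b$. Otherwise, by \eqref{Ebal}, $S_i$ has meridians of both kinds of diameter less than $\kappa\mu$. We add them to the list and go to step $j+1$. This happens at most once for each $i$, so the process stops with $j\le m$.
\end{proof}

\begin{corollary}\label{Csmall}
Suppose $\Sigma$ is balanced.
\begin{enumerate}
\item If $\Sigma$ is pinched, then it has a weak reduction whose curves have diameter less than $2K\eta$ and are more than $2\eta$ apart.
\item If $r$ and $r'$ are small weak reductions of $\Sigma$, then $r\approx r'$.
\end{enumerate}
\end{corollary}
\begin{proof}
Part (1) is Lemma~\ref{Lscale} with $\lambda=2\eta$. For (2), by Lemma~\ref{Lcompatible}(2) we may assume that $r$ and $r'$ lie on the same component $S$. Apply Lemma~\ref{Lscale} to their four curves, with $\lambda=3K\eta$. If the resulting weak reduction is not on $S$, then it is equivalent to both $r$ and $r'$ by Lemma~\ref{Lcompatible}(2). If it is on $S$, then Lemma~\ref{Lcompatible}(3) applies to its curve $b$.
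\end{proof}

\section{Models for wide splittings}\label{Smodel}

Let $\cT$ be a simplicial triangulation of $M$ by geodesic simplices of diameter less than $\eta/10$. For a vertex $v$, let $u_v\colon M\to[0,1]$ be its barycentric coordinate. Put $J=(1/6,1/5)$. A \textbf{level vector} $a$ assigns a number $a_v\in J$ to each vertex $v$. Let $X(a)$ be the union of the spheres $\{u_v=a_v\}$. If $a_v\ne b_v$ for all $v$, put $X(a,b)=X(a)\cup X(b)$.

Each of these complexes is the 2-skeleton of a regular cell decomposition of $M$, whose open cells are given by prescribing the position of every $u_v$ relative to its levels. Indeed, any four levels add up to less than one. So the closure of such a set, if not empty, is the product of a cube, a simplex and the cone on a link in $\cT$. Each closed cell lies in the star of a vertex of $\cT$, and hence has diameter less than $\eta/5$. Moving the levels gives an ambient isotopy of the decomposition. We can therefore identify every $X(a)$ with one fixed complex $X_1$, and every $X(a,b)$ with one fixed complex $X_2$. We use a varying level vector because a fixed 1-skeleton may meet a surface of small area many times.

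Let $X$ be one of these complexes. A \textbf{pattern} in $X$ is a graph $G\subset X$ that misses the vertices, meets the edges in finitely many points, and meets each face in disjoint properly embedded arcs. We require each of the points to be an endpoint of an arc in every face at its edge. The number of points is the \textbf{weight} of $G$. Up to isotopy preserving the cells, there are finitely many patterns of bounded weight, and they can be listed.

A pattern meets the boundary of each 3-cell in disjoint curves. Capping these off by disjoint disks in the 3-cells gives a closed surface $F(G)$. A \textbf{marking} of $G$ is a choice of a label, thick or thin, and of a transverse orientation for each component of $F(G)$.

We say $\Sigma$ is transverse to $X$ if it is transverse to the intersection of each cell of $X$ with each simplex of $\cT$. Its weight is then the number of points in which it meets the edges of $X$.

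\begin{lemma}\label{Lmodel}
Suppose $\Sigma$ is wide and transverse to $X$. Each component $S$ of $\Sigma$ contains a unique component of $\Sigma\cap X$ whose complement in $S$ consists of open disks. The union $G$ of these graphs is a pattern, and $\Sigma$ is isotopic to $F(G)$ relative to a neighborhood of $G$.
\end{lemma}
\begin{proof}
Since $\Sigma$ is wide, every curve in $S-X$ is inessential. In particular this holds for the boundary curves of a regular neighborhood $P$ of $S\cap X$ in $S$. Delete from $S$ the maximal disks bounded by these curves. What remains is connected, has positive genus, and is a component either of $P$ or of the closure of $S-P$. It contains an essential curve, so it is a component of $P$. This gives the required graph. It meets every essential curve in $S$, so it is unique. It is not a circle inside a face, so $G$ is a pattern. Finally, $\Sigma$ and $F(G)$ are both obtained by capping off a neighborhood of $G$ in $\Sigma$ with disks, and Lemma~\ref{Lcap} applies.
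\end{proof}

We call $G$, with the marking induced by $\Sigma$, the \textbf{model} of $\Sigma$ in $X$. Note that the model in $X(a)$ is contained in the model in $X(a,b)$. We say $\Sigma$ is \textbf{generic} if it is transverse to the simplices of $\cT$ outside a finite set. Given $L$, a level vector $a$ is \textbf{admissible} for $\Sigma$ if $\Sigma$ is transverse to $X(a)$ and its weight plus the length of $\Sigma\cap X(a)$ is less than $L$. After a $C^1$-small perturbation of $\Sigma$, the vector $a$ is still admissible and gives the same model.

\begin{lemma}\label{Llevels}
Let $\theta=30\Lambda\nu$, where $\nu$ is the number of vertices of $\cT$ and $\Lambda$ is a Lipschitz constant for all the $u_v$. Let $L\ge4(\theta+\theta^2)A$ and $L'=(2+4\theta)L$. Suppose $\Sigma$ is generic and $\area(\Sigma)<A$. Then $\Sigma$ has an admissible level vector. If $a$ and $a'$ are admissible, there is an admissible $b$ such that $\Sigma$ is transverse to $X(a,b)$ and to $X(a',b)$, with weight at most $L'$ in each.
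\end{lemma}
\begin{proof}
Give $J^\nu$ the uniform probability measure. By Sard's theorem, applied in each simplex, all the transversality conditions hold almost everywhere. By the coarea formula, the mean length of $\Sigma\cap X(a)$ is less than $\theta A$. By the area formula for the maps $(u_v,u_w)\colon\Sigma\to\mathbb R^2$, the mean weight is less than $\theta^2A$. So the admissible vectors have measure at least $3/4$.

Let $a$ be admissible. The curves $\Sigma\cap X(a)$ have length less than $L$, so the mean over $b$ of the number of points in $\Sigma\cap X(a)\cap X(b)$ is at most $\theta L$. This number is at most $4\theta L$ outside a set of measure at most $1/4$. The same holds for $a'$. Any admissible $b$ outside these two sets and a null set will do.
\end{proof}

\section{Balanced isotopies of bounded area}\label{Spath}

Let $\Diff_0(M)$ be the identity component of the diffeomorphism group of $M$. By a theorem of Gabai \cite{Ga}, it is contractible. A \textbf{family} is a continuous map into $\Diff_0(M)$. Families can be smoothed without affecting any of the strict inequalities below.

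We use the min-max theorem of Simon and Smith \cite{CD, DP}, with the genus bound of Ketover \cite{Ke}, in the following form. The statement with several parameters is \cite[Theorem 2.1]{CGK}. Formulations that allow disconnected surfaces are in \cite{CL, CLW}. The case $k=0$ is the theorem of Meeks, Simon and Yau \cite{MSY}.

\begin{theorem}\label{Tminmax}
Let $F\subset M$ be a smooth closed orientable surface whose components have genera adding up to $\gamma$. Let $\varphi$ be a family over the ball $B^k$, $k\ge0$. Let $w$ be the infimum of $\max_x\area(\psi_x(F))$ over the families $\psi$ homotopic to $\varphi$ relative to $\partial B^k$. Suppose that $w>0$ and that $w>\area(\varphi_x(F))$ for all $x\in\partial B^k$. Then $w=\sum n_j\area(\Gamma_j)$ for some closed connected embedded minimal surfaces $\Gamma_j$ and positive integers $n_j$ with
\[
\sum_{\Gamma_j\text{ orientable}}n_j\,g(\Gamma_j)+\frac12\sum_{\Gamma_j\text{ non-orientable}}n_j\,(g(\Gamma_j)-1)\le\gamma .
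\]
Here the genus of a non-orientable surface is its number of crosscaps.
\end{theorem}

A minimal surface $\Gamma$ in $M$ has curvature at most $-1$, so $\area(\Gamma)\le-2\pi\chi(\Gamma)$. Hence $w\le4\pi\gamma$ in Theorem~\ref{Tminmax}, as observed in \cite{CGK}. The genera of the thick components of $\Sigma$ add up to at most $d$, and the sum for the thin components is no larger. So we have $\gamma\le2d$ for $\Sigma$ and for every surface obtained by compressing it.

Let $D$ be a meridian disk in a body $C$, with a product neighborhood $D\times[-\delta,\delta]$. For $0\le u<1$, let $D_u\subset D$ be the concentric disk of radius $1-u$. To \textbf{pinch} along $D$ is to apply an ambient isotopy $p_u$, supported near $D\times[-\delta,\delta]$, such that $p_0$ is the identity, $p_u(D)=D_u$, and $p_u(C)$ is $C$ with $(D-D_u)\times(-\delta,\delta)$ removed and the corners rounded. Note that $\partial_+C$ stays in $C$ during the isotopy.

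We can pinch along a system $\cD$ of disjoint disks simultaneously. Let $F$ be the surface obtained by compressing $\Sigma$ along $\cD$, using the same product neighborhoods. We need two evident properties.
\begin{enumerate}
\item[(P1)] Given a compact set of diffeomorphisms $\varphi$, we can choose $\delta$ so small that $\varphi(F)$ and all the surfaces $\varphi p_u(\Sigma)$ have area less than
\[
\area(\varphi(\Sigma))+2\sum_{D\in\cD}\area(\varphi(D))+1 .
\]
\item[(P2)] As $u\to1$, the diameter and the area of $\psi(D_u)$ tend to zero, and the area of $\psi p_u(\Sigma)$ tends to that of $\psi(F)$. The convergence is uniform for $\psi$ in a compact set.
\end{enumerate}
We say $\varphi$ is \textbf{$(\alpha,\cD)$-controlled} if $\area(\varphi(\Sigma))<\alpha$ and, for each $D\in\cD$, the disk $\varphi(D)$ has diameter less than $\eta$ and area less than $1$.

\begin{lemma}\label{Lextend}
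Let $\cD$ consist of at most $2d+2$ disjoint meridian disks, and let $\alpha>8\pi d$ and $k\ge0$. Every $(\alpha,\cD)$-controlled family over $\partial B^k$ extends to an $(\alpha+4d+6,\cD)$-controlled family over $B^k$.
\end{lemma}
\begin{proof}
Let $\varphi$ be the given family and put $\alpha'=\alpha+4d+5$. Choose $\delta$ by (P1). For $x\in\partial B^k$, we then have $\area(\varphi_x(F))<\alpha'$, and $\varphi_xp_u$ is $(\alpha',\cD)$-controlled for every $u$. Since $\Diff_0(M)$ is contractible, $\varphi$ extends over $B^k$. By Theorem~\ref{Tminmax} and the bound $4\pi\gamma\le8\pi d$, there is an extension $\psi$ with $\area(\psi_x(F))<\alpha'$ for all $x$. By (P2), there is a $u_1$ such that every $\psi_xp_{u_1}$ is $(\alpha'+1,\cD)$-controlled. Use this family on a smaller concentric ball, and use $\varphi_xp_u$, $0\le u\le u_1$, on the remaining collar.
\end{proof}

\begin{notation}\label{Ngiven}
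Let $\cX_d$ be a finite set of splittings as in Notation~\ref{Nconst}. For each of them we choose one lower and one upper meridian disk at every thick component. We assume that $R$ is so small that, for each $Y\in\cX_d$,
\begin{equation}\label{ER}
\parbox{0.85\textwidth}{a loop of diameter at most $R$ that lies in $Y$, or in a body of $Y$, is null-homotopic in $Y$, or in that body, respectively.}
\end{equation}
Let $A_0>8\pi d$ be a number such that, for each $Y\in\cX_d$,
\begin{equation}\label{EA}
\area(Y)+2\,(\text{total area of the chosen disks})+1<A_0 .
\end{equation}
Put $A=A_0+(d+2)(4d+6)$. An \textbf{end} for $\Sigma$ is either a weak reduction of $\Sigma$, or a diffeomorphism in $\Diff_0(M)$ that carries $\Sigma$ to a member of $\cX_d$.
\end{notation}

The point of the next proposition is that $A$ does not depend on $\Sigma$ or on the ends.

\begin{proposition}\label{Ppath}
Let $e_0$ and $e_1$ be ends for $\Sigma$. There is a path $\varphi_s$, $0\le s\le1$, in $\Diff_0(M)$ such that every $\varphi_s(\Sigma)$ is balanced and has area less than $A$. For $j=0,1$, if $e_j$ is a diffeomorphism then $\varphi_j=e_j$, and if $e_j$ is a weak reduction then the curves of $\varphi_j(e_j)$ have diameter less than $\eta$.
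\end{proposition}
\begin{proof}
Let $Q=[-1,1]^m$, with coordinates $t_1,\dots,t_m$. We construct a family $\varphi$ over $[0,1]\times Q$ such that
\begin{enumerate}
\item[(i)] all the surfaces $\varphi_{s,t}(\Sigma)$ have area less than $A$,
\item[(ii)] $h_i(\varphi_{s,t}(\Sigma))$ is non-positive when $t_i=-1$ and non-negative when $t_i=1$,
\item[(iii)] the condition on $e_j$ holds at every point of $\{j\}\times Q$.
\end{enumerate}

For each end we select meridian disks $D_i^-$ and $D_i^+$ at every $S_i$. If the end is a diffeomorphism, we pull back the disks chosen in Notation~\ref{Ngiven}. If it is a weak reduction, we use its two disks on the component that carries it, and any disks elsewhere. For each $i$ and each sign, join the disk for $e_0$ to the disk for $e_1$ by a sequence $D^\pm_{i,0},\dots,D^\pm_{i,l}$ of meridian disks, with consecutive ones disjoint or equal.

Divide $[0,1]$ into consecutive closed intervals $I_0,\dots,I_l$, and give $[0,1]\times Q$ the product cell structure. For a closed cell $\tau$, let $\cD(\tau)$ consist of the disks $D^\pm_{i,q}$ such that $\tau\subset I_q\times\{t_i=\pm1\}$. If $\tau\subset\{j\}\times Q$ and $e_j$ is a weak reduction, we also put the two disks of $e_j$ in $\cD(\tau)$. Each $\cD(\tau)$ consists of at most $2d+2$ disjoint disks, since opposite faces of $Q$ do not meet and different thick components bound different bodies. Moreover $\cD(\tau)\subset\cD(\tau')$ whenever $\tau'$ is a face of $\tau$.

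If $e_j$ is a diffeomorphism, define a family over $Q$ by
\[
\chi^u_t=e_j\circ\prod_{i=1}^m p^{\,i,\operatorname{sign}(t_i)}_{u|t_i|},
\]
where $p^{i,\pm}$ is the pinch along the disk $D_i^\pm$ selected for this end. The factors have disjoint supports. By (P1) and \eqref{EA}, we may assume that $\area(\chi^u_t(\Sigma))<A_0$ for all $u$ and $t$. Choose $u_1$ so close to $1$ that $\chi^{u_1}$ is $(A_0,\cD(\tau))$-controlled on each cell $\tau$ of $\{j\}\times Q$, and put $\varphi=\chi^{u_1}$ on $\{j\}\times Q$.

Now extend $\varphi$ over the remaining cells in order of dimension, applying Lemma~\ref{Lextend} with $\cD=\cD(\tau)$ to each cell $\tau$. There are at most $d+2$ dimensions, so (i) holds. When $t_i=-1$, some lower meridian on $S_i$ has image of diameter less than $\eta$. Thus $\hat\rho_i^-=\eta\le\hat\rho_i^+$. The case $t_i=1$ is symmetric, so (ii) holds. Condition (iii) holds at the ends that are weak reductions.

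At an end that is a diffeomorphism, we attach the homotopy $\chi^u$, $0\le u\le u_1$, from the constant family $e_j$ to $\chi^{u_1}$, and rescale $s$. This gives (iii) and preserves (i). To check (ii), let $t_i=-1$, and let $V$ be the lower body of $e_j(\Sigma)$ at $e_j(S_i)$. The surfaces $\chi^u_t(S_i)$ all lie in $V$. Suppose $c\subset S_i$ is essential and $\chi^u_t(c)$ has diameter at most $R$. By \eqref{ER}, $\chi^u_t(c)$ is null-homotopic in $V$, and hence so is $e_j(c)$. By Dehn's lemma, $c$ is a lower meridian. Applying this to the upper meridians gives $\hat\rho_i^-\le\hat\rho_i^+$. Again the case $t_i=1$ is symmetric.

Finally, consider the map $[0,1]\times Q\to\mathbb R^m$ with coordinates $h_i(\varphi_{s,t}(\Sigma))+t_i/4$. Approximate it within $1/8$ by a smooth map $f$, such that $0$ is a regular value of $f$ and of its restrictions to the two end cubes. By (ii), $f_i$ has the sign of $t_i$ on the faces $t_i=\pm1$. So $f^{-1}(0)$ is a compact 1-manifold with boundary in the end cubes. It meets $\{0\}\times Q$ in an odd number of points, because $f$ has degree one there. Hence one of its arcs joins $\{0\}\times Q$ to $\{1\}\times Q$. Along this arc $|h_i|\le 3/8$ for all $i$, so the arc gives the required path.
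\end{proof}

\section{Proof of the main theorem for hyperbolic manifolds}\label{Sproof}

A geodesic triangulation of $M$ with algebraic edge lengths can be found algorithmically \cite{Man, Ku}. We give its simplices the barycentric coordinates of the hyperboloid model, and we use the resulting PL structure. The input surfaces are transferred to this structure by searching for a common subdivision. We can then compute upper bounds for lengths, areas and Lipschitz constants, and positive lower bounds for Lebesgue numbers.

We also use the standard algorithms of normal surface theory \cite{JT, Mat}. They recognize balls and compression bodies, decide whether a given subsurface of $\partial_+C$ contains a meridian, and find a meridian disk if it does. In particular, we can decide whether a marked surface is a reduced splitting, and we can construct $\Sigma_r$ from $\Sigma$ and $r$.

\begin{theorem}\label{Tgraph}
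There is an algorithm which, given $M$, $g$, $d$ and a finite set $\cX$ of reduced splittings with genus at most $g$ and complexity at most $d$, determines which members of $\cX$ lie in the same component of $\cG_d$.
\end{theorem}
\begin{proof}
We use induction on $d$. For $d<5$ the graph is empty. Let $\cX_d\subset\cX$ consist of the members of complexity exactly $d$.

First we compute the constants. Find disks as in Notation~\ref{Ngiven}, and a number $A_0$ satisfying \eqref{EA}. For each $Y\in\cX_d$, take a triangulation of $M$ with $Y$ as a subcomplex. An open vertex star meets $Y$, and each body of $Y$, in a set that is empty or contractible. Choose $R$ so that $3R$ is less than a Lebesgue number for each of these covers by stars, and for the one given by the original triangulation. Then $R$ is less than the injectivity radius. Also \eqref{ER} holds, and it continues to hold after an isotopy that moves points by less than $R/2$. We now have $\eta$ and $A$, and we construct $\cT$ by subdividing.

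Perturb each $Y\in\cX_d$ into general position with respect to $\cT$, keeping \eqref{ER} and \eqref{EA}. By \eqref{ER}, $Y$ is wide. Choose a level vector $a_Y$ with $Y$ transverse to $X(a_Y)$. Choose $L$ and $L'$ as in Lemma~\ref{Llevels}, with $L$ so large that each $a_Y$ is admissible for $Y$. For the purposes of the proof we round the corners of $Y$ and of its disks. If this is done closely enough, $Y$ becomes smooth and generic, and neither the inequalities nor the model in $X(a_Y)$ change.

Next we build a finite graph $\cH$. Its vertices are the members of $\cX$, the splittings added in (3) below, and certain marked patterns. The patterns are those $G$ in $X_1$ or $X_2$, of weight at most $L'$, for which $F(G)$ is a reduced splitting with genus at most $g$ and complexity $d$. There are four types of edges.
\begin{enumerate}
\item Join each $Y\in\cX_d$ to its model in $X(a_Y)\cong X_1$.
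\item Let $G\subset X_2$ be a vertex. Choose one of the two spheres around each vertex of $\cT$, and let $X'\cong X_1$ be the union of the chosen spheres. Suppose $G'$ is a union of components of $G\cap X'$, one on each component of $F(G)$, such that $F(G)-G'$ consists of open disks. Join $G$ to $G'$, with the induced marking. Do this for every $X'$ that has such a $G'$.
\item Let $G\subset X_1$ be a vertex. Consider each pair of disjoint subgraphs $G^-$, $G^+$ of $G$ on the same thick component of $F(G)$. Suppose that disjoint regular neighborhoods of $G^-$ and $G^+$ in $F(G)$ contain a lower and an upper meridian, respectively. Then choose one such pair of meridians $r$, add $F(G)_r$ as a vertex, and join it to $G$.
\item Join two vertices of complexity less than $d$ if they lie in the same component of $\cG_{d-1}$. This can be decided by the induction hypothesis.
\end{enumerate}
The algorithm outputs the partition of $\cX$ by the components of $\cH$.

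By Lemma~\ref{Lcap}, edges of types (1) and (2) join isotopic splittings. So vertices that are connected in $\cH$ are connected in $\cG_d$. For the converse, form a graph $\cH^+$ from $\cH$ and $\cG_{d-1}$ by joining each vertex of $\cH$ of complexity less than $d$ to its isotopy class in $\cG_{d-1}$. Because of the edges of type (4), two vertices of $\cH$ that are connected in $\cH^+$ are connected in $\cH$.

Let $\Sigma$ be generic and balanced, with genus at most $g$, complexity $d$ and area less than $A$. We associate some vertices of $\cH^+$ with $\Sigma$. If $\Sigma$ is wide, we take its models in $X(a)$ for all admissible $a$. If $\Sigma$ is pinched, we take the reductions $\Sigma_r$ for all small $r$. By Lemma~\ref{Llevels} and Corollary~\ref{Csmall}(1), there is at least one vertex in each case.

\vspace{8pt}
\noindent
\emph{Claim 1}. All the vertices associated with $\Sigma$ lie in one component $\Phi(\Sigma)$ of $\cH^+$.
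\begin{proof}[Proof of Claim 1]
Suppose $\Sigma$ is wide and $a$, $a'$ are admissible. Choose $b$ by Lemma~\ref{Llevels}. The models of $\Sigma$ in
\[
X(a),\quad X(a,b),\quad X(b),\quad X(a',b),\quad X(a')
\]
are vertices of $\cH$, and consecutive ones are joined by edges of type (2). If $\Sigma$ is pinched, the reductions $\Sigma_r$ with $r$ small lie in one component by Corollary~\ref{Csmall}(2).

It remains to connect the two kinds of vertices when $\Sigma$ is both wide and pinched. Let $G\subset\Sigma$ be the model for an admissible level vector, and let $(c^-,c^+)$ be given by Corollary~\ref{Csmall}(1). Let $G^\pm$ be the union of the boundaries of those disks of $\Sigma-G$ whose closures meet $c^\pm$. Since $c^\pm$ is essential, it meets the boundary of each of these disks. Each boundary lies in one closed 3-cell. So $G^\pm$ is within $\eta/5$ of $c^\pm$. It follows that $G^-$ and $G^+$ are disjoint and have diameter less than $2K\eta+\eta/2$.

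Pushing $c^\pm$ away from an interior point of each disk isotopes it into a regular neighborhood of $G^\pm$. So in (3) the algorithm chose a weak reduction $r$ for this pair of subgraphs. We may shrink the two regular neighborhoods as much as we like. Then $r$ lies in the common part of $\Sigma$ and $F(G)$, and it is small. By Lemma~\ref{Lmodel}, $F(G)_r$ is isotopic to $\Sigma_r$. Thus an edge of type (3) connects $G$ to $\Sigma_r$.
\end{proof}

For an end $e$ of a splitting $\Sigma$ of complexity $d$, let $[e]$ be the component of $\cH^+$ that contains $\Sigma_e$ if $e$ is a weak reduction, and the one that contains $e(\Sigma)\in\cX_d$ otherwise.

\vspace{8pt}
\noindent
\emph{Claim 2}. Any two ends $e_0$, $e_1$ for the same $\Sigma$ satisfy $[e_0]=[e_1]$.
\begin{proof}[Proof of Claim 2]
Take the path $\varphi_s$ of Proposition~\ref{Ppath}. Perturb it into general position with respect to $\cT$, keeping fixed any end that is a diffeomorphism. The conclusions of the proposition persist, and now every $\varphi_s(\Sigma)$ is generic.

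The component $\Phi(\varphi_s(\Sigma))$ is locally constant in $s$. Indeed, a wide surface stays wide, and an admissible level vector stays admissible and gives the same model. A pinched surface stays pinched, and a small weak reduction stays small and gives the same reduction up to isotopy.

If $e_j$ is a diffeomorphism, then $\Phi(\varphi_j(\Sigma))=[e_j]$ by an edge of type (1). If $e_j$ is a weak reduction, then $\varphi_j(\Sigma)$ is pinched and $\varphi_j(e_j)$ is small, so again $\Phi(\varphi_j(\Sigma))=[e_j]$.
\end{proof}

Now suppose two members of $\cX$ are joined by a path in $\cG_d$, possibly of length zero. Adjacent vertices have different complexities, so the vertices of complexity $d$ are isolated on the path. Let $\Sigma$ be one of them. On each side of $\Sigma$, either the path ends at a member of $\cX_d$, or it continues to a reduction of $\Sigma$. By Lemma~\ref{Lcompatible}(1), such a reduction is connected in $\cG_{d-1}$ to some $\Sigma_r$. So the two sides give two ends for $\Sigma$, and Claim 2 connects them in $\cH^+$. The rest of the path lies in $\cG_{d-1}$. Hence the two members of $\cX$ are connected in $\cH^+$, and therefore in $\cH$.
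\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tmain} for hyperbolic manifolds]
Splittings of different genera are not isotopic. For splittings of the same genus $g$, Lemma~\ref{Lgraph} and Theorem~\ref{Tgraph} decide isotopy. Apply this test to the list in Theorem~\ref{TLi}, with each splitting taken in both orders, and discard the repetitions.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Tsi}]
Let $\Sigma$ be a Heegaard splitting of genus $g$. Build $\cH$ with $\cX=\{\Sigma\}$ and $d=5^g$. We show that $\Sigma$ has a weak reduction if and only if edges of types (1) and (2) connect it to a vertex that has an edge of type (3).

The condition is sufficient, since those edges preserve the isotopy class. Conversely, let $r$ be a weak reduction, and take the path in Claim 2 from the identity to $r$. Let $s_0$ be the first time at which $\sigma(\varphi_s(\Sigma))=3\eta/2$. The surfaces are wide for $s\le s_0$, so their models are connected to $\Sigma$ by edges of types (1) and (2). At time $s_0$ the surface is also pinched. By the proof of Claim 1, its model has an edge of type (3).
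\end{proof}

\section{The Seifert fibered and reducible cases}\label{Srest}

Now let $M$ be any closed orientable atoroidal 3-manifold. By the geometrization theorem \cite{MT}, each prime summand of $M$ is either hyperbolic or Seifert fibered over $S^2$ with at most three exceptional fibers. We can enumerate triangulated models of the connected sums of such manifolds, and search until one of them has a subdivision in common with $M$. So we may assume that the summands, and their Seifert invariants, are known.

It suffices to construct a complete list without repetition in each genus. Indeed, PL isotopies can be enumerated, so a search will then match any given splitting with a unique member of the list.

\subsection*{Seifert fibered manifolds}
Here the classification is known. Much of it is stated for unordered splittings, so we also have to say which splittings are \textbf{reversible}, that is, which $(V,W)$ are isotopic to $(W,V)$. We use the following observation. Let $c$ be the core of a solid torus summand of $W$, and let $\beta$ be a radial arc from $c$ to $\partial W$. Then $V\cup N(c\cup\beta)$ is one side of a stabilization of $(V,W)$, because $c$ is parallel into $\partial W$.

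The manifold $S^3$ has one splitting in each genus \cite{Wa}. Every splitting of $S^2\times S^1$ is a stabilization of one of genus one \cite{Wa}. The core of either solid torus is isotopic to an $S^1$ factor by the light bulb trick, so there is one splitting in each positive genus.

A lens space $L(p,q)$ has one unordered splitting in each positive genus \cite{BO}. In genus one it is reversible exactly when $q\equiv\pm1\pmod p$. This condition is necessary because the two cores must be homologous up to sign. It is sufficient because the solid tori are then the preimages of the hemispheres under a circle bundle over $S^2$. In higher genus the splitting is always reversible. Indeed, by the observation above, a neighborhood of the two cores joined by an arc is a stabilization of both solid tori.

Suppose there are three exceptional fibers $f_1,f_2,f_3$, so that the Heegaard genus is two. We use the following results.
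\begin{enumerate}
\item The splittings of genus two, ordered and unordered, are classified up to isotopy explicitly in terms of the Seifert invariants \cite{BCZ, BoO}.
\item Every irreducible splitting is vertical or horizontal \cite{MS}. Here the vertical ones have genus two, and a horizontal Heegaard surface is the union of two pages of an open book whose binding is a fiber.
\item There is at most one irreducible horizontal splitting of genus greater than two. It occurs at a fiber that has a horizontal splitting of such a genus, and whose multiplicity exceeds the least common multiple of the other multiplicities \cite{Se}.
\item Given two unordered splittings, a single stabilization of the one with the larger genus is isotopic to a stabilization of the other \cite{Sc2}.
\end{enumerate}
A horizontal splitting is reversible, by turning the pages. A reducible splitting is stabilized \cite{Wa}, and by (4) there is only one unordered stabilized splitting in each genus $g\ge3$. It remains to check that this splitting is reversible, and it is enough to do so for $g=3$.

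Write the exterior of the exceptional fibers as $P\times S^1$, where $P$ is a pair of pants. Let $V_{ij}$ be a neighborhood of $f_i$, $f_j$ and a horizontal arc joining them. Its complement $W_{ij}$ is a handlebody. A spine of $W_{ij}$ consists of the third fiber, a horizontal loop around either one of $f_i$ and $f_j$, and a horizontal arc joining these two. Consider the graph formed by $f_1$, $f_2$, a horizontal arc between them, and a horizontal loop around $f_2$ based on this arc. A neighborhood of the graph is a stabilization of $V_{12}$, since the loop is parallel into $\partial V_{12}$. By the observation above, it is also a stabilization of $W_{23}$. Permuting the indices, we see that $V_{12}$, $W_{23}$, $V_{13}$ and $W_{12}$ all become isotopic after one stabilization. So the stabilized splitting is reversible. This gives the required lists for Seifert fibered manifolds.

\subsection*{Connected sums}
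Let $M=M_1\#\cdots\#M_k$, where $k\ge2$ and the $M_i$ are prime and different from $S^3$. Let $E$ be a union of $k-1$ disjoint spheres that cut $M$ into punctured copies of the $M_i$. A splitting is \textbf{aligned} with $E$ if its surface meets each sphere in one circle. It then induces a splitting $H_i$ of each $M_i$.

The isotopy classes of the $H_i$ determine the aligned splitting $H_1\#\cdots\#H_k$ up to isotopy. Indeed, a Heegaard surface carries the whole fundamental group, so an isotopy of $H_i$ can be corrected to one that fixes the balls used for the sum. We use two theorems.
\begin{enumerate}
\item Every splitting of $M$ is isotopic to one that is aligned with $E$ (Scharlemann \cite{Sch}).
\item Suppose two isotopic systems of essential spheres are aligned with the same splitting. Then they are related by a sequence of isotopies through aligned systems, eyeglass twists and bubble moves (Freedman and Scharlemann \cite{FS}).
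\end{enumerate}
An eyeglass twist is an ambient isotopy that returns the splitting to itself. A bubble move passes a standard genus one summand of the splitting through one sphere. By a \textbf{transfer} on a tuple $(H_1,\dots,H_k)$, we mean a destabilization of one entry together with a stabilization of another.

\begin{lemma}\label{Lsum}
Two tuples of isotopy classes have isotopic connected sums if and only if they are related by a sequence of transfers.
\end{lemma}
\begin{proof}
A transfer does not change the sum, because stabilization is well defined. For the converse, fix a splitting $H$ of $M$, and let $E'$ be a system that is aligned with $H$ and isotopic to $E$. Choose a diffeomorphism $\chi$, isotopic to the identity, with $\chi(E')=E$. Then $\chi(H)$ is aligned with $E$ and defines a tuple.

This tuple does not depend on $\chi$. Two choices differ by a diffeomorphism $\omega$ that preserves $E$ and is isotopic to the identity. The groups $\pi_1(M_i)$ are non-conjugate free factors of $\pi_1(M)$, and each is its own normalizer. So $\omega$ preserves each punctured summand, and it induces an orientation-preserving diffeomorphism of $M_i$ that is trivial in $\mathrm{Out}(\pi_1(M_i))$. If $M_i$ is irreducible, such a diffeomorphism is isotopic to the identity; see \cite{GMT} for the hyperbolic case, and \cite{Wa2, Sco, BoO, McC} for the Seifert fibered cases. If $M_i=S^2\times S^1$, its splittings are determined by their genus. In both cases $\omega$ preserves the isotopy class of the $i$th entry.

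It follows that the tuple is unchanged when $E'$ is altered by an isotopy through aligned systems or by an eyeglass twist. A bubble move changes it by a transfer. Now suppose that $H$ and $\chi(H)$ are both aligned with $E$, where $\chi$ is isotopic to the identity. Applying the theorem of Freedman and Scharlemann to $E$ and $\chi^{-1}(E)$ shows that their tuples are related by transfers.
\end{proof}

We have complete lists without repetition for every $M_i$, and we can identify the stabilization of each listed splitting. So we can construct the finite graph whose vertices are the tuples of total genus $g$ and whose edges are the transfers. By Scharlemann's theorem and Lemma~\ref{Lsum}, its components correspond bijectively to the isotopy classes of genus $g$ splittings of $M$. Choosing one tuple from each component gives the required list. This completes the proof of Theorem~\ref{Tmain}. \qed

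\end{document}
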